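# Varadhan's formula for the Brownian motion on non-simple conformal loop ensemble gaskets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $\kappa'\in(4,8)$, Miller and Yuan constructed a canonical geodesic metric $\mathfrak d$ and, separately, a canonical Brownian motion on the gaskets of $\mathrm{CLE}_{\kappa'}$. For $\kappa'=6$ these are the scaling limits of the chemical distance and of the random walk on critical percolation clusters. We prove that they are related in the same way as the distance and the Brownian motion of a Riemannian manifold. Almost surely, the heat kernel satisfies
$$-t^{1/(w-1)}\log p_t(x,y)\longrightarrow k\,\mathfrak d(x,y)^{w/(w-1)}\qquad (t\to0)$$
for deterministic constants $w>1$ and $k>0$. The asymptotics are uniform down to distances $t^{1/w-\varepsilon}$. We also prove a Schilder-type large deviation principle, and show that short bridges follow geodesics at constant speed.

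## 1. Introduction

### 1.1. Overview

A large critical percolation cluster has two natural geometries, one given by its shortest paths and one by its random walk. Both now have continuum versions. Building on [AMY25b], Miller and Yuan constructed the geodesic metric [MY25a] and the Brownian motion [MY25b] on the gaskets of the conformal loop ensemble $\mathrm{CLE}_{\kappa'}$, $\kappa'\in(4,8)$. Đanković, Markering, Miller and Yuan [DMMY26] proved that for $\kappa'=6$ these describe the scaling limit of critical site percolation on the triangular lattice.

On a Riemannian manifold, Varadhan's formula [Var67] recovers the distance from the short-time heat kernel. It is not clear from the constructions that anything similar holds on a gasket. The Brownian motion is defined through effective resistances, which depend on all paths between two points, while the metric sees only the shortest. On the Sierpiński gasket, the limit in the analogous formula does not even exist [Kum97].

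The purpose of this paper is to prove Varadhan's formula on the CLE gaskets. In particular, the geodesic metric can be read off from the diffusion with no reference to the embedding in the plane.

### 1.2. Setup

Fix $\kappa'\in(4,8)$. Let $\Gamma$ be a nested whole-plane $\mathrm{CLE}_{\kappa'}$, with law $\mathbf P$. We use the conventions of [MY25a]. A path is *admissible* if it crosses no loop, and $d_{\rm path}(x,y)$ is the infimum of the Euclidean diameters of admissible paths from $x$ to $y$. The gaskets of $\Gamma$, completed under $d_{\rm path}$, are called *clusters*. Each is a compact space with a continuous map to $\mathbf C$, which we suppress from the notation. For $U$ open, $\Gamma|_U$ is the collection of loops and strands in $U$.

Each cluster $\Upsilon$ carries the following structures.

- The geodesic metric $\mathfrak d$, with length functional $L$ and scaling exponent $\alpha\in[1,1+2/\kappa']$.
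- The gasket measure $\mu$, with scaling exponent $d_{\rm CLE}=1+2/\kappa'+3\kappa'/32$.
- The resistance metric $\mathfrak R$, with scaling exponent $\alpha_{\rm r}>0$.

We fix their normalizations. The Brownian motion $X$ is the diffusion associated with $(\mathfrak R,\mu)$. We write $\mathrm P_x,\mathrm E_x$ for its law and expectation given $\Gamma$, and $p_t$ for its heat kernel with respect to $\mu$. Put
$$\beta=d_{\rm CLE}+\alpha_{\rm r},\qquad w=\beta/\alpha>1 .$$

Let $\tau_y$ be the hitting time of $y$, let $T_U$ be the exit time from $U$, and let $\sigma_u=\inf\{t:\mathfrak d(X_0,X_t)\ge u\}$. For $\lambda>0$ and open $U\subseteq\mathbf C$, define the *travel cost*
$$D^U_\lambda(x,y)=-\log \mathrm E_x\big[e^{-\lambda\tau_y};\,\tau_y<T_U\big],\qquad D_\lambda=D_\lambda^{\mathbf C}.$$

### 1.3. Main results

**Theorem 1.1.** *There is a deterministic $k\in(0,\infty)$ such that the following holds with*
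$$\Phi(u,t)=k\,(u^w/t)^{1/(w-1)} .$$
*Almost surely, for every cluster $\Upsilon$ and every $\varepsilon>0$, for all sufficiently small $t$ and all $x,y\in\Upsilon$,*
$$\big|\log p_t(x,y)+\Phi(\mathfrak d(x,y),t)\big|\le\varepsilon\,\Phi(\mathfrak d(x,y),t)+t^{-\varepsilon}.$$
*In particular, uniformly in $x,y\in\Upsilon$,*
$$\lim_{t\to0}\,-t^{1/(w-1)}\log p_t(x,y)=k\,\mathfrak d(x,y)^{w/(w-1)}. \tag{1.1}$$

We derive this from the asymptotics of the travel cost.

**Theorem 1.2.** *There is a deterministic $m\in(0,\infty)$ such that almost surely, for every cluster $\Upsilon$ and every $\varepsilon>0$, for all sufficiently large $\lambda$, all $x,y\in\Upsilon$ and all $u>0$,*
$$\big|D_\lambda(x,y)-m\lambda^{1/w}\mathfrak d(x,y)\big|\le\varepsilon\lambda^{1/w}\mathfrak d(x,y)+\lambda^\varepsilon, \tag{1.2}$$
$$-\log\mathrm E_x[e^{-\lambda\sigma_u}]\ge(m-\varepsilon)\lambda^{1/w}u-\lambda^\varepsilon. \tag{1.3}$$

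The two constants are related by $k=(w-1)(m/w)^{w/(w-1)}$. By (2.2) below, (1.2) also holds with $D_\lambda$ replaced by $-\log g_\lambda$, where $g_\lambda=\int_0^\infty e^{-\lambda t}p_t\,dt$ is the massive Green's function.

For a path $\gamma\colon[0,1]\to\Upsilon$ that is absolutely continuous for $\mathfrak d$, let $|\dot\gamma|$ be its metric speed and set
$$I(\gamma)=k\int_0^1|\dot\gamma|(s)^{w/(w-1)}\,ds.$$
Set $I(\gamma)=\infty$ for all other paths.

**Theorem 1.3.** *Almost surely, the following hold for every cluster $\Upsilon$ and all $x,y\in\Upsilon$.*

1. *As $t\to0$, the laws of $(X_{ts})_{s\in[0,1]}$ under $\mathrm P_x$ satisfy a large deviation principle on the space of continuous paths from $x$, with the uniform topology. The speed is $t^{-1/(w-1)}$ and the good rate function is $I$.*
2. *For each $\delta>0$ there is $c>0$ such that the following holds for small $t$. Under the bridge from $x$ to $y$ of duration $t$, the path $(X_{ts})_{s\in[0,1]}$ is within uniform distance $\delta$ of a constant-speed geodesic from $x$ to $y$ with probability at least $1-\exp(-ct^{-1/(w-1)})$.*

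By local absolute continuity, the three theorems also hold for the compactly contained clusters of a nested $\mathrm{CLE}_{\kappa'}$ in a simply connected domain.

We do not determine the values of $\alpha$, $\alpha_{\rm r}$ or $k$. The results concern the continuum objects, and we do not prove lattice estimates that are uniform in the mesh size.

### 1.4. Relationship to other work

**1.4.1. CLE gaskets.** The on-diagonal exponent of $p_t$ is found in [MY25b, Proposition 1.5], using Croydon's estimates for resistance forms [Cro07]. Those estimates are expressed in the resistance metric and do not identify the off-diagonal rate. The main external input here is the uniqueness theorem of [MY25a]. An upgrade from an implicit normalization to an exact power, which we also need, was carried out for the gasket measure in [MY26].

**1.4.2. Other fractals.** On the Sierpiński gasket, both (1.1) and the large deviation principle hold only along geometric sequences of times, with limits that depend on the sequence [Kum97, BK00]. See [ACK23] for a survey. Off-diagonal estimates in random planar geometries include [BCK21] for the uniform spanning tree and [DZZ19] for Liouville Brownian motion.

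**1.4.3. Superlocalization.** Lévy and Souillard [LS87] predicted that impurity states on a critical cluster decay faster than exponentially in the Euclidean distance. Harris and Aharony [HA87] argued that the typical decay is governed by the chemical distance. Theorem 1.2 establishes the latter picture for the continuum Green's function, with a deterministic rate.

**1.4.4. Methods.** We borrow several standard ideas:

- the use of $D_\lambda$ as a distance, from the theory of Lyapunov exponents in random potentials [Szn98, Zer98];
- the chaining of exit times, from [BB89];
- an induction that tolerates one bad region at each scale, from multiscale analysis [DK89];
- the use of the Efron–Stein inequality to show that a local metric is determined by its environment, from [GM20].

### 1.5. Outline

Section 2 states the results that we cite. In Section 3 we prove a decoupling inequality for CLE whose additive error is an arbitrarily high power of the ratio of scales.

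Section 4 uses it to show that an inequality between $D_\lambda$ and $\mathfrak d$, once it is likely on one window of scales, holds at all larger scales with almost the same constant. We apply this twice. In Section 5 it gives bi-Lipschitz bounds between $\lambda^{-1/w}D_\lambda$ and $\mathfrak d$. In Section 6 we show that along one sequence $\lambda_n\to\infty$ the normalized cost converges to a metric satisfying the axioms of [MY25a], and hence to $m\mathfrak d$. The second application then extends this from the sequence to all $\lambda$, which excludes oscillations and slowly varying corrections.

Section 7 proves Theorems 1.1 and 1.3.

## 2. Preliminaries

Balls $B(z,r)$, neighborhoods and diameters are Euclidean unless we say otherwise. We write $A(z,r,R)$ for an annulus. A quantity is $o^\infty(\delta)$ if it is $O(\delta^b)$ for every $b$. The law $\mathbf P$ is invariant under translation and scaling. By local finiteness, a bounded set meets only finitely many clusters of diameter at least any given positive number.

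Let $\mathbf P_\rho$ be the law of a nested $\mathrm{CLE}_{\kappa'}$ in $B(0,\rho)$. For $U\Subset B(0,\rho)$, the laws of $\Gamma|_U$ under $\mathbf P$ and $\mathbf P_\rho$ are equivalent [MY25a, Section 7.2].

### 2.1. The geodesic metric

Write $\mathfrak d^U(x,y)$ for the infimum of the lengths of admissible paths from $x$ to $y$ in $U$.

**Theorem 2.1** ([MY25a, Theorem 1.7]). *Up to a deterministic factor, $\mathfrak d$ is the only $\Gamma$-measurable family of metrics on the clusters with the following properties: the metrics are geodesic and $d_{\rm path}$-continuous, they commute almost surely with each translation, and the internal metric in each open set $U$ is determined by $\Gamma|_U$. Scaling $\Gamma$ by $\Lambda$ multiplies $\mathfrak d$ by $\Lambda^\alpha$.*

Fix a compact set $K$ and $a>0$. By [MY25a, Proposition 1.9], with probability $1-o^\infty(\delta)$, all $x,y\in K$ in a common cluster satisfy
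$$\begin{aligned} d_{\rm path}(x,y)<\delta&\ \Longrightarrow\ \mathfrak d^{B(x,3\delta)}(x,y)<\delta^{\alpha-a},\\ d_{\rm path}(x,y)\ge\delta&\ \Longrightarrow\ \mathfrak d(x,y)>\delta^{\alpha+a}. \end{aligned} \tag{2.1}$$

### 2.2. The Brownian motion

We use the following from [MY25b, Theorems 1.4, 1.6 and 1.7].

- On each cluster, $X$ is a conservative $\mu$-symmetric diffusion, and $\mathfrak R$ induces the $d_{\rm path}$-topology.
- The law of $X$ killed at $T_U$ is a function of $\Gamma|_U$. This function commutes with translations and does not depend on the ambient domain.
- Scaling space by $\Lambda$ scales time by $\Lambda^\beta$.

Thus $D_\lambda$ for $\Gamma$ corresponds to $D_{\lambda\Lambda^{-\beta}}$ for $\Lambda\Gamma$.

As on any compact resistance space with a finite measure of full support [Kig12], $X$ is Feller and the kernels $p_t$ and $g_\lambda$ are continuous and symmetric. Moreover $p_t(y,y)$ decreases in $t$ to $1/\mu(\Upsilon)$. Hence, for $\lambda\ge1$ and $t\le1$,
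$$e^{-D_\lambda(x,y)}=\frac{g_\lambda(x,y)}{g_\lambda(y,y)},\qquad \frac1{\lambda\mu(\Upsilon)}\le g_\lambda(y,y)\le\sup g_1,\qquad \sup p_t\le\frac{e\sup g_1}{t}. \tag{2.2}$$
The Green's function of $X$ killed at $y$, with one argument equal to $x$, is at most $\mathfrak R(x,y)$. Therefore
$$\mathrm E_x[\tau_y\wedge T_U]\le\mathfrak R(x,y)\,\mu(\Upsilon\cap U). \tag{2.3}$$

The cost $D^U_\lambda$ increases in $\lambda$ and decreases in $U$. By the strong Markov property it satisfies the triangle inequality. For the same reason, for any stopping time $\sigma$, set $S$ and point $z$,
$$\mathrm E_x[e^{-\lambda\sigma};X_\sigma\in S]\le\exp\Big(-D_\lambda(x,z)+\sup_{v\in S}D_\lambda(v,z)\Big). \tag{2.4}$$

We need two tail bounds, which we use only in the unit disk. Let $K=\overline B(0,1/2)$ and $a>0$. With $\mathbf P_1$-probability $1-o^\infty(\delta)$, every cluster $\Upsilon$ of diameter at least $1/16$ satisfies
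$$\mu(\Upsilon\cap K)\le\delta^{-a},\qquad \sup\{\mathfrak R(x,y):x,y\in\Upsilon\cap K,\ d_{\rm path}(x,y)<\delta\}\le\delta^{\alpha_{\rm r}/2}. \tag{2.5}$$
The first bound follows from [MY26, Proposition 1.4] by covering $K$ with small balls. The second is [AMY25b, Corollary 5.19], the estimate for general CLE metrics that also gives the first line of (2.1), applied to the resistance metric of [MY25b].

### 2.3. Multichordal CLE

Let $U\Subset V$ be bounded and simply connected. The *partial exploration* for $(U,V)$ reveals the maximal loop segments that meet $V^c$ and avoid $U$. The unexplored component containing $U$ is a domain with finitely many marked points on $\partial U$, which the unexplored strands link in pairs. We call this marked domain, together with the interior link pattern, the *state*. The following facts are from [AMY25a], in the form given in [MY25a].

**(C1)** Given the partial exploration and the state, the unexplored part is a multichordal CLE whose law depends only on the state [MY25a, Section 2.4].

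**(C2)** For $Q\Subset U$, the resulting law of $\Gamma|_Q$ is continuous in total variation as a function of the state, for the Carathéodory topology [MY25a, Propositions 2.5 and 2.7]. These laws therefore form a separable set. If $U,V$ are concentric disks and the marked points are at least a fixed distance apart, they form a totally bounded set [MY25a, proof of Lemma 7.4].

Take $U_j=B(0,2\cdot2^{-j})$ and $V_j=B(0,3\cdot2^{-j})$. Let $S_j$ be the state, and let $\mathcal F_j$ be generated by $S_j$ and the partial exploration. Then $(\mathcal F_j)$ is a filtration, $\mathcal F_j$ determines $\Gamma$ outside $\overline{V_j}$, and $S_{j+1}$ is a function of $\Gamma|_{B(0,\frac74 2^{-j})}$. Let $E^{\rm sep}_j$ be the event that the marked points of $S_j$ are at mutual distances at least $r_{\rm sep}2^{-j}$.

**(C3)** For every $b$ there are $r_{\rm sep}>0$ and $C$ such that, with probability at least $1-C2^{-bn}$, at least $9n/10$ of the events $E_1^{\rm sep},\dots,E_n^{\rm sep}$ occur [MY25a, Lemma 2.11].

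These facts are stated there for proper domains. Property (C1) passes to the whole plane by the domain Markov property. The constants in (C3) do not depend on the starting scale, so it passes to the limit $\mathbf P_\rho\to\mathbf P$ as $\rho\to\infty$. This limit holds in total variation on bounded sets, by the coupling that constructs the whole-plane CLE [MWW15] and by (C2) with no marked points.

## 3. Decoupling

The purpose of this section is to prove the following proposition and three related lemmas.

**Proposition 3.1.** *For every $b>0$ there is $C$ such that the following hold.*

1. *Let $K\ge2$. If $G$ is determined by $\Gamma|_{B(z,r)}$ and $H$ is determined by $\Gamma$ outside $\overline B(z,Kr)$, then*
$$\mathbf P[G\cap H]\le C(\log K)\,\mathbf P[G]\,\mathbf P[H]+CK^{-b}.$$
2. *If $\rho_1,\dots,\rho_n$ are consecutive powers of $2$ and $G_i$ is determined by $\Gamma|_{B(0,\rho_i)}$, then*
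$$\mathbf P\Big[\bigcap_iG_i\Big]\le C\sum_i\mathbf P_{4\rho_i}[G_i]+C2^{-bn}.$$

*Proof.* Choose $r_{\rm sep}$ from (C3) and let $\eta>0$. Fix $j$. Let $\nu$ be the conditional law of $S_{j+1}$ given $\mathcal F_j$. Let $\pi$ and $\pi'$ be the laws of $S_{j+1}$ under $\mathbf P$ and $\mathbf P_{4\cdot2^{-j}}$, so that $\pi\ll\pi'$. For $M>1$ define the $\mathcal F_j$-measurable set of states
$$\mathcal A_j=\Big\{\frac{d\nu}{d(\nu+\pi)}\le\frac M{M+1}\Big\}\cap\Big\{\frac{d\pi}{d\pi'}\le M\Big\}.$$
On $\mathcal A_j$ we have $\nu\le M\pi\le M^2\pi'$. Also
$$\pi(\mathcal A_j^c)\le\varepsilon_M:=M^{-1}+\pi(d\pi/d\pi'>M),$$
and $\varepsilon_M\to0$ as $M\to\infty$.

By (C2), we can split $E_j^{\rm sep}$ into finitely many events $W\in\mathcal F_j$, on each of which $\nu$ varies by at most $\eta$ in total variation. Discard those of probability zero. The average of $\nu$ over $W$ is a measure bounded by $\pi/\mathbf P[W]$. So on $W$,
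$$\nu(\mathcal A_j^c)\le\eta+\varepsilon_M/\mathbf P[W]\le2\eta$$
once $M$ is large. By scale invariance, $M$ can be chosen independently of $j$.

Let $Z_j=E_j^{\rm sep}\cap\{S_{j+1}\in\mathcal A_j\}\in\mathcal F_{j+1}$. We have shown that $\mathbf P[E_j^{\rm sep}\setminus Z_j\mid\mathcal F_j]\le2\eta$. By (C3) and a union bound over the set of separated scales,
$$\mathbf P[\text{none of }Z_1,\dots,Z_n\text{ occurs}]\le C2^{-bn}+2^n(2\eta)^{9n/10}\le C'2^{-bn} \tag{3.1}$$
if $\eta$ is small.

Now let $H\in\mathcal F_j$, and let $G$ be determined by $\Gamma|_{U_{j+1}}$, where $U_{j+1}=B(0,2^{-j})$. By (C1), the conditional probability of $G$ given $\mathcal F_{j+1}$ is a function $f(S_{j+1})$, and $f$ is the same under $\mathbf P$ and $\mathbf P_{4\cdot2^{-j}}$. Thus
$$\mathbf P[H\cap Z_j\cap G]\le\mathbf E\Big[\mathbf 1_H\int_{\mathcal A_j}f\,d\nu\Big]\le M^2\,\mathbf P[H]\min\big(\mathbf P[G],\mathbf P_{4\cdot2^{-j}}[G]\big).$$
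Sum over $j\le n$ and add (3.1). After translating and scaling, this gives the first claim with $n=\lfloor\log_2K\rfloor-1$. Taking $H$ to be the sure event gives the second. ∎

**Lemma 3.2.** *If $Q_1,\dots,Q_n$ are open squares with disjoint closures, the joint law of $(\Gamma|_{Q_i})_i$ is absolutely continuous with respect to the product of its marginals.*

*Proof.* Take squares $Q_1\Subset U\Subset V$ with $\overline V$ disjoint from the other $\overline{Q_i}$. Let $\nu$ be the conditional law of $\Gamma|_{Q_1}$ given the partial exploration and the state, and let $\pi$ be its unconditional law.

By (C2), the probability space splits into countably many events on each of which $\nu$ varies by at most $\eta$. Averaging over these events as above shows that $\nu$ is almost surely within $\eta$ of a measure that is absolutely continuous with respect to $\pi$. Since $\eta$ is arbitrary, $\nu\ll\pi$. The partial exploration determines $\Gamma|_{Q_i}$ for $i\ge2$, so the lemma follows by induction. ∎

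**Lemma 3.3.** *For every $b$ there are $N,C$ such that the following holds with probability at least $1-CK^{-b}$, for any $z$, $\rho>0$ and $K\ge2$. The points of $B(z,\rho)$ whose clusters exit $B(z,K\rho)$ can be covered by $N$ sets of $d_{\rm path}$-diameter less than $3K\rho$.*

*Proof.* By (C3), with the stated probability there is a separated scale between $\rho$ and $K\rho$. It has at most $N=N(r_{\rm sep})$ marked points, so the loops cross $A(z,\rho,K\rho)$ at most $N$ times.

These crossings divide the annulus into at most $N$ sectors. Two admissible crossings in the same sector are joined by an admissible path in the closed annulus, as in [MY25a, proof of Lemma 3.2]. Each point in the statement is joined inside $\overline B(z,K\rho)$ to an admissible crossing. Group the points by sector. ∎

**Lemma 3.4.** *There is $\theta>0$ such that, with $\mathbf P$-probability $1-o^\infty(\delta)$,*
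$$\mathrm E_x[\tau_y\wedge T_{B(0,2)}]\le\delta^\theta$$
*whenever $x,y\in B(0,1)$ lie in a cluster of diameter at least $1/\delta$ and $d_{\rm path}(x,y)<\delta$.*

*Proof.* Take $\theta=\alpha_{\rm r}/8$. Let $\rho$ range over the powers of $2$ in $[4,\delta^{-\theta/\beta}]$. Let $G_\rho$ be the event that the inequality fails for some $x,y\in B(0,1)$ with $d_{\rm path}(x,y)<\delta$ that are joined to $\partial B(0,\rho/2)$ by an admissible path. This event is determined by $\Gamma|_{B(0,\rho)}$. If the conclusion of the lemma fails, then every $G_\rho$ occurs.

Under $\mathbf P_{4\rho}$, rescale to the unit disk. The cluster of $x$ then has diameter at least $1/16$. By (2.3) and (2.5) with $a=\theta$, outside an event of probability $o^\infty(\delta)$ the expectation in question is at most
$$(4\rho)^\beta\delta^{4\theta}\delta^{-\theta}\le4^\beta\delta^{2\theta}\le\delta^\theta .$$
So $\mathbf P_{4\rho}[G_\rho]=o^\infty(\delta)$ uniformly in $\rho$. Apply Proposition 3.1(2) with $b$ arbitrarily large. ∎

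## 4. Induction on scales

In this section we propagate bounds on travel costs from one scale to a much larger one.

For $r\ge1$ put $\ell_r=r^{0.95\alpha}$. Let $\Upsilon(z,r)$ be the set of cluster points in $B(z,r)$ that are joined to $\partial B(z,2r)$ by an admissible path. We define three events.

- $E^{\rm loc}_{z,r}$: every admissible crossing of $A(z,r,2r)$ has length greater than $3\ell_r$.
- $E^-_{z,r}(\lambda,c)$: $E^{\rm loc}_{z,r}$ occurs, and $\mathrm E_x[e^{-\lambda\sigma_{\ell_r}}]\le e^{-c\ell_r}$ for all $x\in\Upsilon(z,r)$.
- $E^+_{z,r}(\lambda,c)$: $E^{\rm loc}_{z,r}$ occurs, and $D_\lambda^{B(z,3r)}(x,y)\le c\ell_r$ for all $x\in\Upsilon(z,r)$ and all $y$ with $\mathfrak d(x,y)\le\ell_r$.

On $E^{\rm loc}_{z,r}$, paths of length $3\ell_r$ from $B(z,r)$ stay in $B(z,2r)$. All three events are therefore determined by $\Gamma|_{B(z,3r)}$. By (2.1) and scaling, $E^{\rm loc}_{z,r}$ fails with probability $o^\infty(1/r)$. Write
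$$q^\pm(r,\lambda,c)=1-\mathbf P[E^\pm_{0,r}(\lambda,c)].$$

For the upper bound we also need a rough estimate that lets us pass through a bad region. With $R=r^{3/2}$, let $F_r(\lambda,c)$ be the event that
$$D_\lambda^{B(0,3R)}(x,y)\le c\,r^{1.3\alpha}$$
whenever $x,y$ lie in a cluster of diameter at least $R$ and are joined by an admissible path in $B(0,5R/2)$ of length at most $2r^{1.25\alpha}$.

**Lemma 4.1.** *For each $b\ge5$ there is $r_0$ such that the following hold for all $r\ge r_0$ and all $\lambda,c>0$, with $R=r^{3/2}$.*

1. *If $q^-(r,\lambda,c)\le r^{-b}$, then $q^-(R,\lambda,(1-r^{-0.1})c)\le R^{-b}$.*
2. *If $q^+(r,\lambda,c)\le r^{-b}$ and $\mathbf P[F_r(\lambda,c)]\ge1-R^{-b}/2$, then $q^+(R,\lambda,(1+r^{-0.1})c)\le R^{-b}$.*

*Proof. Step 1. There is only one bad region.* Call $z\in r\mathbf Z^2\cap B(0,3R)$ *bad* if the relevant event $E^\pm_{z,r}(\lambda,c)$ fails. There are $O(r)$ grid points. Apply Proposition 3.1(1) with $K=r^{0.1}/6$ and a large exponent. The probability that two bad points are more than $r^{1.1}$ apart is then
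$$O(r^{2-2b}\log r)=o(R^{-b}).$$

Next apply Lemma 3.3 at each grid point, with $\rho=2r^{1.1}$, the same $K$ and a large exponent. Also apply (2.1), scaled by $R$. For some $N=N(b)$, the following hold with probability $1-o(R^{-b})$.

- The event $E^{\rm loc}_{0,R}$ occurs.
- For each grid point $z$ and each cluster of diameter at least $R$, the part of the cluster in $B(z,2r^{1.1})$ is a union of $N$ sets of $d_{\rm path}$-diameter less than $r^{1.2}$.
- Any two points $u,v$ in one of these sets are joined by an admissible path in $B(u,3r^{1.2})$ of length at most $r^{1.25\alpha}$.

The error terms do not depend on $\lambda$ or $c$. Work on the intersection of these events, and assume that all bad points are within $r^{1.1}$ of each other.

Let $x\in\Upsilon(0,R)$. Its cluster $\Upsilon$ has diameter at least $R$. If there is a bad point $z_*$, let
$$W=\Upsilon\cap B(z_*,2r^{1.1})=W_1\cup\dots\cup W_N$$
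be the decomposition above. Otherwise let $W=\varnothing$. Every point of $(\Upsilon\cap B(0,2R))\setminus W$ lies in $\Upsilon(z,r)$ for a grid point $z$ that is not bad. We call these points *good*.

We will shorten sequences $x_0,\dots,x_n$ in $\Upsilon\cap B(0,2R)$ as follows. Start at $x_0$. From a good point $x_i$, step to $x_{i+1}$. From $x_i\in W_l$, jump to $x_{(i'+1)\wedge n}$, where $i'$ is the last index with $x_{i'}\in W_l$. Each $W_l$ is used at most once, so we reach $x_n$ with at most $N$ jumps.

*Step 2. The lower bound.* Start $X$ at $x$. Let $t_0=0$, let $t_{i+1}$ be the first time after $t_i$ at which $X$ is at $\mathfrak d$-distance $\ell_r$ from $X_{t_i}$, and put $x_i=X_{t_i}$.

Suppose $\sigma_{\ell_R}<\infty$, and let $n$ be the last index with $t_n\le\sigma_{\ell_R}$. The points $x_0,\dots,x_n$ lie in $B(0,2R)$. If $n'$ of the points $x_0,\dots,x_{n-1}$ are good, the shortened sequence gives
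$$\ell_R-\ell_r\le\mathfrak d(x_0,x_n)\le n'\ell_r+N(r^{1.25\alpha}+\ell_r).$$
Since $\ell_R=r^{1.425\alpha}$ and $\alpha\ge1$, for large $r$ we get
$$n'\ge n_*:=\lceil(1-r^{-0.1})\ell_R/\ell_r\rceil.$$
So $\sigma_{\ell_R}$ is at least the total duration of the first $n_*$ steps that start at good points. Given the past, each such duration has Laplace transform at most $e^{-c\ell_r}$. Hence $\mathrm E_x[e^{-\lambda\sigma_{\ell_R}}]\le e^{-c\ell_rn_*}$, which proves (1).

*Step 3. The upper bound.* Assume also that $F_r(\lambda,c)$ occurs, and let $\mathfrak d(x,y)\le\ell_R$. A geodesic from $x$ to $y$ stays in $B(0,2R)$. Divide it into at most $\ell_R/\ell_r+1$ pieces of length at most $\ell_r$, and shorten the sequence of endpoints.

Each step from a good point costs at most $c\ell_r$. The two ends of a jump are joined in $B(0,5R/2)$ by a path of length at most $r^{1.25\alpha}+\ell_r$, so the jump costs at most $cr^{1.3\alpha}$. For large $r$,
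$$D_\lambda^{B(0,3R)}(x,y)\le c(\ell_R+\ell_r+Nr^{1.3\alpha})\le(1+r^{-0.1})c\ell_R .$$
This proves (2). ∎

The losses in Lemma 4.1 are summable along $r,r^{3/2},r^{9/4},\dots$. Iterating, and using that the events are monotone in $c$, gives the following.

**Corollary 4.2.** *Let $b\ge5$ and $\varepsilon\in(0,1)$. If $r_1$ is large enough in terms of $b$ and $\varepsilon$ alone, the following holds for all $\lambda,c>0$ and either sign. Suppose that*
$$q^\pm(r,\lambda,c)\le r^{-b}\quad\text{for all }r\in[r_1,r_1^{3/2}].$$
*For the sign $+$, suppose also that $\mathbf P[F_r(\lambda,c)]\ge1-r^{-3b/2}/2$ for all $r\ge r_1$. Then $q^\pm(r,\lambda,(1\pm\varepsilon)c)\le r^{-b}$ for all $r\ge r_1$.*

**Definition 4.3.** A number $a>0$ is an *upper $b$-rate* if there is $\lambda_1>0$ with $q^+(r,\lambda_1,a\lambda_1^{1/w})\le r^{-b}$ for all large $r$. A *lower $b$-rate* is defined in the same way using $q^-$.

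Although the definition involves only one value of $\lambda$, scaling turns it into a statement about all values.

**Lemma 4.4.** *Let $a$ be an upper or lower $b$-rate. There is $C$ such that, for all $\lambda>0$ and $0<\rho\le R$, the corresponding statement below holds with probability at least*
$$1-C(R/\rho)^2(\lambda^{1/\beta}\rho)^{-b},$$
*simultaneously for all clusters $\Upsilon$ of diameter greater than $4\rho$.*

*Upper rate. If $\gamma$ is a path in $\Upsilon\cap B(0,R)$ from $x$ to $y$, and $U$ is its $4\rho$-neighborhood, then*
$$D_\lambda^U(x,y)\le a\lambda^{1/w}(L(\gamma)+\rho^\alpha). \tag{4.1}$$

*Lower rate. For $x\in\Upsilon\cap B(0,R)$ we have $\mathrm E_x[e^{-\lambda T_{B(x,3\rho)}}]\le1/4$. If $\Upsilon\subseteq B(0,R)$, then also*
$$-\log\mathrm E_x[e^{-\lambda\sigma_u}]\ge a\lambda^{1/w}(u-\rho^\alpha)\quad\text{for all }u>0. \tag{4.2}$$

*Proof.* Let $\Lambda=(\lambda/\lambda_1)^{1/\beta}$ and $r=\Lambda\rho$. By enlarging $C$ we may assume that $r$ is large. With the stated probability, $\Lambda\Gamma$ satisfies $E^\pm_{z,r}(\lambda_1,a\lambda_1^{1/w})$ for all $z\in r\mathbf Z^2\cap B(0,2\Lambda R)$. Every point of $\Lambda(\Upsilon\cap B(0,R))$ lies in one of the sets $\Upsilon(z,r)$.

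For (4.1), divide $\Lambda\gamma$ into at most $\Lambda^\alpha L(\gamma)/\ell_r+1$ pieces of length at most $\ell_r$. For (4.2), the rescaled process must complete $\lfloor\Lambda^\alpha u/\ell_r\rfloor$ steps of size $\ell_r$. In both cases use $\ell_r\le\Lambda^\alpha\rho^\alpha$ and $\lambda_1^{1/w}\Lambda^\alpha=\lambda^{1/w}$. Finally, the process must complete one step before leaving $B(x,3\rho)$, which gives the bound $1/4$. ∎

## 5. Bi-Lipschitz bounds

**Proposition 5.1.** *For every $b\ge5$ there exist a lower $b$-rate and an upper $b$-rate.*

*Proof. Step 1. A lower rate.* Take $r_1$ as in Corollary 4.2 with $\varepsilon=1/2$, and so large that $E^{\rm loc}_{0,r}$ fails with probability at most $r^{-b}/2$ for $r\ge r_1$.

Only finitely many clusters meet the sets $\Upsilon(0,r)$ with $r\in[r_1,r_1^{3/2}]$. On each of them $X$ is a Feller diffusion on a compact space, so
$$\sup_x\mathrm E_x[e^{-\lambda\sigma_{\ell_{r_1}}}]\to0\quad\text{as }\lambda\to\infty.$$
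Hence $q^-(r,\lambda_1,1)\le r^{-b}$ throughout this window if $\lambda_1$ is large. By Corollary 4.2, $\lambda_1^{-1/w}/2$ is a lower $b$-rate.

*Step 2. A rough upper bound.* We claim that with probability $1-o^\infty(\delta)$,
$$D_1^{B(0,2)}(x,y)\le1 \tag{5.1}$$
whenever $x\in B(0,1/2)$ lies in a cluster of diameter at least $1/\delta$ and $\mathfrak d(x,y)\le\delta^2$.

Since $\alpha<2$, by (2.1) we may assume that all such pairs satisfy $d_{\rm path}(x,y)<\delta$. Write $T=T_{B(0,2)}$ and $\lambda=\delta^{-\theta}/4$. Lemma 3.4 gives
$$\mathrm E_x[e^{-\lambda(\tau_y\wedge T)}]\ge1-\lambda\delta^\theta=3/4.$$
Step 1 applies to every $b$. So Lemma 4.4 with $R=1$ and $\rho=1/3$ gives $\mathrm E_x[e^{-\lambda T}]\le1/4$ with probability $1-o^\infty(\delta)$. Subtracting, we get $\mathrm E_x[e^{-\lambda\tau_y};\tau_y<T]\ge1/2$. As $\lambda\ge1$ for small $\delta$, this proves (5.1).

*Step 3. An upper rate.* Take $\delta=r^{-0.01}$ and apply a union bound to translates of (5.1). With probability $1-o^\infty(1/r)$,
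$$D_1^U(x,y)\le1+r^{0.02}L(\gamma)$$
for every path $\gamma\subseteq B(0,3r^{3/2})$ from $x$ to $y$ in a cluster of diameter at least $r$. Here $U$ is the $3$-neighborhood of $\gamma$.

It follows that $F_r(1,1)$ and $E^+_{0,r}(1,r)$ both fail with probability $o^\infty(1/r)$. For large $r_1$, the hypotheses of Corollary 4.2 therefore hold with $\lambda=1$ and $c=r_1^{3/2}$. ∎

Write $\widehat D^U_\lambda=\lambda^{-1/w}D^U_\lambda$.

**Corollary 5.2.** *There are deterministic $0<m_-\le m_+<\infty$ such that almost surely, on every cluster, uniformly in $x,y,u$ as $\lambda\to\infty$,*
$$m_-\mathfrak d(x,y)-o(1)\le\widehat D_\lambda(x,y)\le m_+\mathfrak d(x,y)+o(1), \tag{5.2}$$
$$-\lambda^{-1/w}\log\mathrm E_x[e^{-\lambda\sigma_u}]\ge m_-u-o(1). \tag{5.3}$$

*Proof.* Apply Lemma 4.4 with $b=5$, fixed $R\in\mathbf N$, $\lambda=2^n$ and $\rho=\lambda^{-1/(2\beta)}$. The failure probabilities are summable in $n$. Monotonicity extends the bounds to all large $\lambda$, at the cost of a factor $2$. The lower bound in (5.2) follows from (5.3), since $\tau_y\ge\sigma_{\mathfrak d(x,y)}$. ∎

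## 6. Identification of the limit

The goal of this section is to prove the next proposition and to deduce Theorem 1.2.

**Proposition 6.1.** *There are a deterministic sequence $\lambda_n\to\infty$ and a deterministic $m\in(0,\infty)$ such that, almost surely, $\widehat D_{\lambda_n}\to m\mathfrak d$ uniformly on each cluster.*

We first work with a fixed $\Gamma$ for which Corollary 5.2 holds. For $U$ open, call a pair $x,y$ in a cluster $\Upsilon$ *$U$-close* if
$$\mathfrak d(x,y)<\frac{m_-}{2m_+}\,\mathfrak d(x,\Upsilon\setminus U),$$
where the distance to the empty set is infinite. These pairs form a neighborhood of the diagonal of $\Upsilon\cap U$. Being $U$-close depends only on lengths of paths in $U$, so it is determined by $\Gamma|_U$.

**Lemma 6.2.** *Every sequence $\lambda_n\to\infty$ has a subsequence along which $\widehat D_{\lambda_n}$ converges uniformly on each cluster. Every such limit $D$ is a geodesic metric with $m_-\mathfrak d\le D\le m_+\mathfrak d$. Moreover, for $U$-close pairs, $\widehat D^U_\lambda(x,y)-\widehat D_\lambda(x,y)\to0$ as $\lambda\to\infty$.*

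*Proof.* The triangle inequality and (5.2) give asymptotic equicontinuity. This yields subsequential limits, which satisfy the stated bounds and the triangle inequality. By (2.2), $D_\lambda(x,y)-D_\lambda(y,x)=O(\log\lambda)$, so $D$ is symmetric.

Let $0<s<D(x,y)$. The compact set $S=\{z:D(x,z)=s\}$ must be hit before $y$. Cover it by finitely many $D$-balls of radius $\eta$ with centers $z_i\in S$. Apply the strong Markov property at the hitting time of $S$, and apply (2.4) to each ball. In the limit we obtain
$$D(x,y)\ge\min_i\big(D(x,z_i)+D(z_i,y)\big)-2\eta.$$
Letting $\eta\to0$ gives $z\in S$ with $D(x,y)=D(x,z)+D(z,y)$. A compact metric space with this property is geodesic.

Finally, let $x,y$ be $U$-close and put $u=\mathfrak d(x,\Upsilon\setminus U)$. The case $u=\infty$ is trivial. Otherwise, (5.3) gives
$$0\le e^{-D_\lambda(x,y)}-e^{-D^U_\lambda(x,y)}\le\mathrm E_x[e^{-\lambda\sigma_u}]\le e^{-\lambda^{1/w}(m_-u-o(1))}. \tag{6.1}$$
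By (5.2), $\widehat D_\lambda(x,y)\le m_-u/2+o(1)$. So the right side of (6.1) is negligible compared with $e^{-D_\lambda(x,y)}$. ∎

The subsequence in Lemma 6.2 may depend on $\Gamma$. To apply Theorem 2.1 we must remove this dependence.

*Proof of Proposition 6.1. Step 1. A stable limit.* Let $\mathcal U$ consist of $\mathbf C$ and all open squares with rational corners. For $U\in\mathcal U$, choose a sequence $(x_i^U)$, measurably in $\Gamma|_U$, that is dense in $\Upsilon\cap U$ for every cluster $\Upsilon$. Put
$$\xi^U_\lambda=\big(\widehat D^U_\lambda(x_i^U,x_j^U)\big)_{i,j}\in[0,\infty]^{\mathbf N^2}.$$
This is a function of $\Gamma|_U$.

The family $\xi_\lambda=(\xi_\lambda^U)_{U\in\mathcal U}$ takes values in a compact metrizable space. So along a deterministic sequence $\lambda_n\to\infty$ it converges stably to some $\xi$, defined on an extension of the probability space [CRV04]. That is,
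$$\mathbf E[f(\Gamma,\xi_{\lambda_n})]\to\mathbf E[f(\Gamma,\xi)]$$
for all bounded measurable $f$ that are continuous in the second variable.

Take $f$ to be the distance to $\{\xi_{\lambda_n}(\Gamma):n\ge n_0\}$, for each $n_0$. This shows that $\xi$ is almost surely an accumulation point of $(\xi_{\lambda_n}(\Gamma))_n$. By Lemma 6.2, $\xi^{\mathbf C}$ extends on each cluster to a geodesic metric $D$ with $m_-\mathfrak d\le D\le m_+\mathfrak d$, and $\xi^U$ agrees with $D$ on $U$-close pairs. In particular, $(\Gamma,\xi^U)$ determines the $D$-length $L_D$ of paths in $U$.

*Step 2. Conditional independence.* Let $Q_1,\dots,Q_l\in\mathcal U$ be squares with disjoint closures, and let $f_1,\dots,f_l$ be continuous. The variables $f_i(\xi^{Q_i}_{\lambda_n})$ converge weak-\* in $L^\infty$ to $\bar f_i=\mathbf E[f_i(\xi^{Q_i})\mid\Gamma]$. So $\bar f_i$ is a function of $\Gamma|_{Q_i}$.

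Under the product of the laws of the $\Gamma|_{Q_i}$, the product $\prod_if_i(\xi^{Q_i}_{\lambda_n})$ converges weak-\* to $\prod_i\bar f_i$. Indeed, it suffices to test against product functions, whose span is dense in $L^1$. By Lemma 3.2, the same convergence holds under $\mathbf P$. Thus $\xi^{Q_1},\dots,\xi^{Q_l}$ are conditionally independent given $\Gamma$.

*Step 3. The limit is determined by $\Gamma$.* Condition on $\Gamma$, and fix two of the points $x_i^{\mathbf C}$, say $x$ and $y$, in a cluster $\Upsilon$. Constants in this step may depend on $\Gamma,x,y$.

Let $\eta$ be a negative power of $2$. Apply Lemma 3.3 at the points of $\eta\mathbf Z^2$ with $\rho=2\eta$, $K=\eta^{-1/2}$ and $b=10$, and use the Borel–Cantelli lemma. Almost surely, for small $\eta$, the part of $\Upsilon$ in any square of side $\eta$ is covered by $N$ closed sets of $\mathfrak d$-diameter at most $\omega_\eta$. Here $\omega_\eta\to0$, by the continuity of $\mathfrak d$.

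Fix an integer $M\ge2$. For $0\le j<M$, let $\mathcal Q_j$ be the family of open squares of side $\eta(1-1/M)$ with lower left corners in $\eta\mathbf Z^2+(j,j)\eta/M$. The squares in one family have disjoint closures. Each point of the plane is left uncovered by at most four families. For a rectifiable path $\gamma$ in $\Upsilon$ let
$$L_j(\gamma)=\sum_{Q\in\mathcal Q_j}L_D(\gamma\cap Q)+m_+L\Big(\gamma\setminus\bigcup\mathcal Q_j\Big),$$
where the length of part of a path means the length accumulated at the corresponding times. Let $Y_j$ be the infimum of $L_j$ over paths from $x$ to $y$.

We have $L_j\ge L_D$. Testing $Y_j$ with a $D$-geodesic therefore gives
$$0\le\frac1M\sum_jY_j-D(x,y)\le\frac{4m_+^2}{m_-M}\,\mathfrak d(x,y). \tag{6.2}$$

By Steps 1 and 2, $Y_j$ is a function of finitely many independent variables $\xi^Q$, and $m_-L\le L_j\le m_+L$. Let $\gamma$ satisfy $L_j(\gamma)\le Y_j+\varepsilon$. Each subpath of $\gamma$, with endpoints $u$ and $v$ say, has $\mathfrak d$-length at most $(m_+\mathfrak d(u,v)+\varepsilon)/m_-$. Otherwise, replacing it by a $\mathfrak d$-geodesic would lower $L_j$ below $Y_j$. Apply this to the whole path, and to the subpaths between the first and last visits to each of the $N$ sets covering $\Upsilon\cap Q$. We get
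$$L(\gamma)\le C,\qquad \max_QL(\gamma\cap Q)\le C(\omega_\eta+\varepsilon).$$

Let $Y_j^Q$ be the value of $Y_j$ after resampling $\xi^Q$. Then $Y_j^Q-Y_j\le m_+L(\gamma\cap Q)+\varepsilon$. Letting $\varepsilon\to0$ gives
$$\sum_Q(Y^Q_j-Y_j)_+^2\le C\omega_\eta.$$
By the Efron–Stein inequality, $\operatorname{Var}(Y_j\mid\Gamma)\le C\omega_\eta$. Together with (6.2), this bounds the conditional standard deviation of $D(x,y)$ by $C(\omega_\eta^{1/2}+M^{-1})$. Let $\eta\to0$ and $M\to\infty$. It follows that $D$ is determined by $\Gamma$.

*Step 4. The axioms.* Stable convergence to a $\Gamma$-measurable limit is convergence in probability. After passing to a deterministic subsequence, $\widehat D_{\lambda_n}\to D$ almost surely at the points $x_i^{\mathbf C}$. By Lemma 6.2, the convergence is then uniform on each cluster.

The metric $D$ is geodesic and $d_{\rm path}$-continuous. It commutes with translations because each $\widehat D_{\lambda_n}$ does. For any open $U$, it equals $\lim_n\widehat D^U_{\lambda_n}$ on $U$-close pairs, so its internal metric in $U$ is determined by $\Gamma|_U$. Theorem 2.1 now gives $D=m\mathfrak d$ for a deterministic $m\in[m_-,m_+]$. ∎

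*Proof of Theorem 1.2.* Take $m$ and $(\lambda_n)$ from Proposition 6.1. Fix $b\ge5$ and $\varepsilon\in(0,1)$. We first show that $(1+\varepsilon)^2m$ is an upper $b$-rate and that $(1-\varepsilon)^2m$ is a lower $b$-rate.

Let $a$ be an upper $(2b+4)$-rate, given by Proposition 5.1. Put $R=r^{3/2}$ and apply Lemma 4.4 in $B(0,3R)$ with $\rho=R^{1/2}$. For large $r$ we have $a(2r^{1.25\alpha}+\rho^\alpha)\le mr^{1.3\alpha}$. Hence
$$\mathbf P[F_r(\lambda,m\lambda^{1/w})]\ge1-CR^{-b-1}\quad\text{uniformly in }\lambda\ge1. \tag{6.3}$$
Fix $r_1$ so large that Corollary 4.2 applies and, for all $r\ge r_1$, the error in (6.3) is at most $R^{-b}/2$ and $E^{\rm loc}_{0,r}$ fails with probability at most $r^{-b}/2$. This choice does not depend on $\lambda$.

Cover a cluster by finitely many small $\mathfrak d$-balls, and apply (2.4) to each with $\sigma=\sigma_u$. Proposition 6.1 then gives, uniformly in $x$ and $u$,
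$$\mathrm E_x[e^{-\lambda_n\sigma_u}]\le\exp\big(-\lambda_n^{1/w}(mu-o(1))\big). \tag{6.4}$$
On $E^{\rm loc}_{0,r}$, a process started in $B(0,r)$ cannot leave $B(0,3r)$ before time $\sigma_{3\ell_r}$. Arguing as in (6.1), with (6.4) for $u=3\ell_r$, we obtain
$$\widehat D_{\lambda_n}^{B(0,3r)}(x,y)\le m\ell_r+o(1)\quad\text{for }x\in\Upsilon(0,r),\ \mathfrak d(x,y)\le\ell_r .$$

Only finitely many clusters are involved when $r\in[r_1,r_1^{3/2}]$, so these estimates are uniform over that window. Thus there is an almost surely finite $n_0$ such that, for $n\ge n_0$ and all $r$ in the window, $E^{\rm loc}_{0,r}$ implies both events $E^\pm_{0,r}(\lambda_n,(1\pm\varepsilon)m\lambda_n^{1/w})$.

Choose $n$ with $\lambda_n\ge1$ and $\mathbf P[n_0>n]\le r_1^{-3b/2}/2$. The hypotheses of Corollary 4.2 then hold for $\lambda=\lambda_n$, which proves the claim about rates.

Now apply Lemma 4.4 with these rates, fixed $R\in\mathbf N$ and $\rho=\lambda^{(\varepsilon/2-1)/\beta}$. The additive errors in (4.1) and (4.2) are $O(\lambda^{\varepsilon/(2w)})$. The failure probability is $O(\lambda^{(2-b\varepsilon/2)/\beta})$, which for $b>4/\varepsilon$ is summable along $\lambda=(1+\varepsilon)^i$. Use the Borel–Cantelli lemma, and use monotonicity for the intermediate values of $\lambda$. Since $\varepsilon$ is arbitrary, (1.2) and (1.3) follow. ∎

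## 7. Heat kernel and large deviations

Fix $\Gamma$ for which Theorem 1.2 holds, and fix a cluster $\Upsilon$. With $k=(w-1)(m/w)^{w/(w-1)}$, we have
$$\Phi(u,t)=\sup_{\lambda>0}\big(m\lambda^{1/w}u-\lambda t\big).$$
Put $h=\Phi(u,t)/(w-1)$. The supremum is attained at $\lambda_*=h/t$, and $m\lambda_*^{1/w}u=wh$.

### 7.1. Proof of Theorem 1.1

The following lemma is a uniform form of the exponential Tauberian theorem [Kas78].

**Lemma 7.1.** *Fix $a>0$. As $t\to0$, uniformly over $x\in\Upsilon$ and over $u$ with $\Phi(u,t)\ge t^{-a}$,*
$$\mathrm P_x[\sigma_u\le t]\le e^{-(1-o(1))\Phi(u,t)}, \tag{7.1}$$
$$\mathrm P_x[\tau_y<t]\ge e^{-(1+o(1))\Phi(u,t)}\quad\text{whenever }\mathfrak d(x,y)=u. \tag{7.2}$$

*Proof.* We may assume that $u$ is at most the $\mathfrak d$-diameter of $\Upsilon$. Then $t^{-1}\le\lambda_*\le Ct^{-w/(w-1)}$ for small $t$, so $\lambda_*^\varepsilon=o(h)$ if $\varepsilon$ is small. Markov's inequality and (1.3) at $\lambda=\lambda_*$ give (7.1).

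For (7.2), let $T=\tau_y/t$. By (1.2), for each fixed $s>0$,
$$\mathrm E_x[e^{-shT}]=\exp\big(-h(ws^{1/w}+o(1))\big).$$
Fix $s>1$, and let $\widetilde{\mathrm P}$ be the probability measure with density proportional to $e^{-shT}$. Compare with the Laplace transforms at $1$ and at $s^2$. Markov's inequality gives
$$\widetilde{\mathrm P}[T\ge1]\le\exp\Big(h\big[w(s^{1/w}-1)-(s-1)+o(1)\big]\Big),$$
$$\widetilde{\mathrm P}[T\le s^{-2}]\le\exp\Big(h\big[(s^2-s)s^{-2}-w(s^{2/w}-s^{1/w})+o(1)\big]\Big).$$
The derivative of $v\mapsto wv^{1/w}$ lies strictly between $s^{-2}$ and $1$ on $(1,s^2]$. So both probabilities tend to zero. For small $t$,
$$\mathrm P_x[T<1]\ge e^{h/s}\,\mathrm E_x[e^{-shT};\,s^{-2}<T<1]\ge\tfrac12\exp\Big(-h\big[ws^{1/w}-s^{-1}+o(1)\big]\Big).$$
As $s\downarrow1$, $ws^{1/w}-s^{-1}$ tends to $w-1$. This proves (7.2). ∎

*Proof of Theorem 1.1.* Let $u=\mathfrak d(x,y)$ and fix $0<a<\min(\varepsilon,1/(w-1))$. The strong Markov property at $\tau_y$ and the bound $p_s(y,y)\ge1/\mu(\Upsilon)$ give
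$$p_t(x,y)\ge\mathrm P_x[\tau_y<t]/\mu(\Upsilon). \tag{7.3}$$

Suppose first that $\Phi(u,t)\ge t^{-a}$. The lower bound follows from (7.2) and (7.3). For the upper bound, fix $\delta\in(0,1/2)$, put $\eta=\delta^w$, and write
$$p_t(x,y)=\int p_{(1-\eta)t}(x,z)\,p_{\eta t}(y,z)\,\mu(dz).$$
Every $z$ satisfies $\mathfrak d(x,z)\ge(1-\delta)u$ or $\mathfrak d(y,z)\ge\delta u$. By (2.2),
$$p_t(x,y)\le\frac C{\eta t}\Big(\mathrm P_x[\sigma_{(1-\delta)u}\le t]+\mathrm P_y[\sigma_{\delta u}\le\eta t]\Big).$$
We have $\Phi(\delta u,\eta t)=\Phi(u,t)$ and $\Phi((1-\delta)u,t)=(1-\delta)^{w/(w-1)}\Phi(u,t)$. So (7.1), with $a/2$ in place of $a$, gives the upper bound once $\delta$ is small.

Now suppose that $\Phi(u,t)<t^{-a}$. The upper bound follows from $p_t\le C/t$. For the lower bound, define $u_t$ by $\Phi(u_t,t)=t^{-a}$, so that $u<u_t$ and $u_t\to0$. For small $t$ there is a point $z$ with $\mathfrak d(x,z)=2u_t$, and then $\mathfrak d(z,y)\in[u_t,3u_t]$. By (7.2),
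$$\mathrm P_x[\tau_y<t]\ge\mathrm P_x[\tau_z<t/2]\,\mathrm P_z[\tau_y<t/2]\ge e^{-Ct^{-a}}.$$
Since $a<\varepsilon$, (7.3) completes the proof. ∎

### 7.2. Proof of Theorem 1.3

Write $v_t=t^{-1/(w-1)}$, so that $\Phi(u,ts)=v_t\Phi(u,s)$. Let $0=s_0<\dots<s_n=1$ and $z_0=x$. By (1.1), the density of $(X_{ts_i})_{1\le i\le n}$ with respect to $\mu^{\otimes n}$ is
$$\exp\Big(-v_t\Big[\sum_i\Phi\big(\mathfrak d(z_{i-1},z_i),s_i-s_{i-1}\big)+o(1)\Big]\Big), \tag{7.4}$$
uniformly in $(z_i)$. Since $\mu$ is finite and has full support, the finite-dimensional marginals satisfy a large deviation principle whose rate is the sum in (7.4).

As $\Phi(u,s)=ks(u/s)^{w/(w-1)}$, the supremum of these sums over partitions is $I(\gamma)$. This is F. Riesz's characterization of paths whose metric speed is in $L^{w/(w-1)}$.

By (7.1) and the Markov property, for fixed $\delta$ and $n$,
$$\mathrm P_x\Big[\max_{i<n}\sup_{s\in[\frac in,\frac{i+1}n]}\mathfrak d(X_{ti/n},X_{ts})\ge\delta\Big]\le n\exp\big(-v_t[\Phi(\delta,1/n)-o(1)]\big). \tag{7.5}$$
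We have $\Phi(\delta,1/n)\to\infty$ as $n\to\infty$, and $\Upsilon$ is compact. So the laws are exponentially tight along every sequence $t\to0$. The first assertion follows from the Dawson–Gärtner theorem and the inverse contraction principle [DZ98, Theorems 4.6.1 and 4.2.4].

For the bridge, let $u=\mathfrak d(x,y)$. On $[0,2t/3]$ its law has density at most $Ct^{-1}/p_t(x,y)=e^{O(v_t)}$ with respect to $\mathrm P_x$. The same holds for its time reversal with respect to $\mathrm P_y$. By (7.5), we can therefore fix $n>3u/\delta$ such that, outside an event of probability $e^{-v_t}$, the rescaled bridge oscillates by less than $\delta/3$ on each interval $[i/n,(i+1)/n]$.

By (7.4) and (1.1), the density of its values at the times $i/n$ is $\exp(-v_t[J+o(1)])$, where $z_n=y$ and
$$J(z_1,\dots,z_{n-1})=\sum_i\Phi\big(\mathfrak d(z_{i-1},z_i),1/n\big)-\Phi(u,1).$$
The function $J$ is continuous. By the triangle inequality and strict convexity, it is nonnegative and vanishes exactly when all consecutive distances equal $u/n$. In that case $z_i=\gamma(i/n)$ for a constant-speed geodesic $\gamma$ from $x$ to $y$.

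By compactness, $J$ is bounded away from zero outside the $\delta/3$-neighborhood of its zero set. So, with probability at least $1-e^{-cv_t}$, the bridge is within $\delta/3$ of such a geodesic at the times $i/n$. With the oscillation bound and $u/n<\delta/3$, it is within $\delta$ of that geodesic at all times. ∎
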